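\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Determination of time-dependent potentials\\[1ex]
from a small part of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the wave equation with smooth time-dependent vector and scalar
potentials on a compact Riemannian manifold, when sources and receivers are
confined to an open subset $\Gamma$ of the boundary and the rest of the
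boundary reflects. We prove that these data determine the potentials at all
times, up to a gauge transform, if every point can be seen from $\Gamma$ and
the medium is known and stationary during one sufficiently long interval of
time. The scalar potential may be unknown up to the boundary; the electric
field is assumed known near the reflecting part. Neither analyticity in time
nor a geometric control condition is needed. If the boundary is strictly
convex, $\Gamma$ can be arbitrarily small. The result also applies to domains
with several obstacles. The main new tool is an energy inequality that
compares the incident and the reflected front of a wave.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n\ge2$
with smooth boundary, for instance the closure of a bounded domain in $\R^n$
with some obstacles removed. On $\R\times M$ we consider
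\begin{equation}\label{eq:P}
Pu:=(\partial_t+iA_0)^2u-(\dv+iA\cdot{})(\nabla+iA)u+Vu=0 .
\end{equation}
The \emph{vector potential} $\cA=A_0\,dt+A$ and the \emph{scalar potential} $V$
are smooth and complex valued, and may depend on $t$ without any restriction
on their growth. Apart from signs, this is the relativistic Schr\"odinger
equation studied by Salazar \cite{Sal}. For $f\in C_0^\infty(\R\times\partial M)$
let $u$ solve \eqref{eq:P} with $u=f$ on $\R\times\partial M$ and $u=0$ for
$t\ll0$. The \emph{Dirichlet to Neumann operator} is
\[
\Lambda f=(\partial_\nu+iA\cdot\nu)u\big|_{\R\times\partial M},
\]
where $\nu$ is the exterior unit normal. Fix a nonempty open set
$\Gamma\subset\partial M$. The \emph{partial data problem} is to find $\cA$
and $V$ from $\Lambda f|_{\R\times\Gamma}$, known for
$f\in C_0^\infty(\R\times\Gamma)$.

For self-adjoint operators with time-independent coefficients such problems
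are solved by the boundary control method of Belishev \cite{Bel}. That method
rests on Tataru's unique continuation theorem \cite{Tat}, which requires
analyticity in $t$ and fails without it \cite{Ali}. Accordingly, Eskin's
theorem \cite{Esk} on time-dependent potentials with data on a part of the
boundary assumes analyticity in time, together with a geometric control
condition.

Without analyticity, Stefanov \cite{Ste} and Ramm and Sj\"ostrand \cite{RS}
determined $V$ from full data, and Salazar \cite{Sal} determined $\cA$ as well.
He also admitted convex obstacles, provided each point lies on a two-dimensional
plane that avoids them. Later work with data on the whole boundary treats curved
backgrounds \cite{FIKO,AFO,FO} and unknown metrics \cite{ORS}. With partial
data, Kian \cite{Kia1,Kia2} recovered time-dependent coefficients in Euclidean
domains from measurements on roughly half of the boundary, supplemented by
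initial and final data. We know of no result for an arbitrarily small $\Gamma$
in which the potential is only smooth in time and is unknown up to the boundary.

In this paper we prove such a result. We say that $\Gamma$ \emph{illuminates}
$M$ if each point is joined to $\Gamma$ by a minimizing geodesic that does not
graze the boundary (Definition \ref{def:sight}). Theorem \ref{thm:DN} says the
following.

\begin{quote}\itshape
Let $\Gamma$ illuminate $M$. Suppose that two pairs of potentials coincide and
are stationary during one time interval longer than $2\max_x d(x,\Gamma)$, and
that their electric fields coincide near $\R\times(\partial M\setminus\Gamma)$.
If their Dirichlet to Neumann operators agree on $\R\times\Gamma$, then they
are gauge equivalent in all of $\R\times M$.
\end{quote}

When $\partial M$ is strictly convex, every nonempty open $\Gamma$ illuminates
$M$, even if $M$ has trapped geodesics or conjugate points. In particular, on
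such a manifold a scalar potential with compact support in time is determined
from any open piece of the boundary, with no further hypothesis. We also obtain
a finite time version in the optimal region (Corollary \ref{cor:convex}), and
uniqueness outside as many as $n$ convex obstacles in $\R^n$, $n\ge2$, or
outside any number of them in suitable position (Theorem \ref{thm:obst}). We do
not treat points in the shadow of $\Gamma$, and we have not been able to remove
the hypothesis on the electric field. That hypothesis is void when only $V$ is
unknown.

The proof does not use the light ray transform. We look at an earliest point
where the potentials differ, and estimate their difference by the energy flux
through a family of wave fronts. Away from the reflecting boundary this is the
argument of Krishnan, Rakesh and Senapati \cite{KRS1,KRS2}, developed on
Lorentzian manifolds in \cite{ORS,FO}; a gauge defined by a wave equation also
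appears in \cite{KRS1}. At the reflecting boundary that argument breaks down.
Each wave there has a second front which is as strong as the first, so the
unknown appears on both sides of the estimate with no small factor. We use
instead a variable coefficient form of the boost energy of a wedge in Minkowski
space, a classical quantity in relativity. It compares the fluxes through the
two fronts with constant exactly one, and the time lag between the fronts then
gives a strict gain. This step is the main new idea.

Section \ref{sec:gauge} fixes the gauge. Section \ref{sec:GO} constructs
progressing waves along lines of sight, and Section \ref{sec:Green} rewrites
the data in terms of them by Green's formula. The two energy inequalities are
proved in Section \ref{sec:flux} and the uniqueness theorems in Section
\ref{sec:main}. Obstacles are discussed in Section \ref{sec:obst}.

\section{Gauge equivalence}\label{sec:gauge}

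We compare two pairs $(\cA^{(j)},V^{(j)})$, $j=1,2$, with operators $P_j$ and
$\Lambda_j$.

\begin{defn}
The two pairs are \emph{gauge equivalent} in an open set
$\cO\subset\R\times M$ if there is $\varphi\in C^\infty(\cO)$, vanishing on
$\cO\cap(\R\times\Gamma)$, such that
\[
\cA^{(2)}=\cA^{(1)}+d\varphi,\qquad V^{(2)}=V^{(1)}\qquad\text{in }\cO .
\]
\end{defn}

In that case $P_2=e^{-i\varphi}P_1e^{i\varphi}$, so pairs that are gauge
equivalent in $\R\times M$ have the same partial data.

We shall mostly work with the transpose $Q$ of $P$, which is obtained by
changing $\cA$ to $-\cA$. We write it as
\[
Q=\Box+Y+q,\qquad \Box=\partial_t^2-\Delta_g,
\]
with a complex vector field $Y$ and a function $q$. For
$h\in C_0^\infty(\R\times\partial M)$ we denote by $v^h$ the solution of
\[
Qv^h=0,\qquad v^h|_{\R\times\partial M}=h,\qquad v^h=0\ \text{ for }t\gg0 .
\]

Let $d$ be the intrinsic distance of $M$ and
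$J^\pm(t_0,x_0)=\{(t,x): d(x,x_0)\le\pm(t-t_0)\}$. A set $\cO$ is a
\emph{past set} if $J^-(\cO)=\cO$. We use the standard existence and
regularity theory of the mixed Dirichlet problem \cite[\S24.1]{Hor}. We also
use finite speed of propagation: a solution that vanishes for $t\ll0$, and
whose source and boundary values are supported in a closed set
$S\subset\{t\ge0\}$, is supported in $J^+(S)$; likewise with time reversed.

Unless the contrary is stated, \emph{the two pairs of potentials coincide for
$t\le0$}. The natural candidate for the gauge is then
\begin{equation}\label{eq:phi}
\varphi(t,x)=\int_0^t\big(A_0^{(2)}-A_0^{(1)}\big)(s,x)\,ds .
\end{equation}
The operator $\tilde P_1=e^{-i\varphi}P_1e^{i\varphi}$ has vector potential
$\cA^{(1)}+d\varphi$, and its transpose is
$\tilde Q_1=e^{i\varphi}Q_1e^{-i\varphi}=\Box+\tilde Y_1+\tilde q_1$. By
construction, $\tilde Y_1$ and $Y_2$ have the same $\partial_t$ component. Set
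\[
F=\supp\big(\cA^{(1)}+d\varphi-\cA^{(2)}\big)\cup\supp\big(V^{(1)}-V^{(2)}\big).
\]
This is a closed subset of $\{t\ge0\}$, and it is the support of the
coefficients of $\tilde Q_1-Q_2$. The set $J^+(F)$ is also closed. Our aim is
to show that $F$ is empty.

The \emph{electric field} of $\cA$ is $E=\partial_tA-d_xA_0$. Our hypothesis at
the reflecting boundary is
\begin{equation}\tag{E}\label{E}
E^{(1)}=E^{(2)}\quad\text{in a neighborhood of }
\R\times(\partial M\setminus\Gamma).
\end{equation}

\begin{prop}\label{prop:E}
If \eqref{E} holds, then $Q_2-\tilde Q_1=V^{(2)}-V^{(1)}$ near
$\R\times(\partial M\setminus\Gamma)$.
\end{prop}

\begin{proof}
The form $B=\cA^{(1)}+d\varphi-\cA^{(2)}$ has no $dt$ component, vanishes for
$t\le0$, and satisfies $\partial_tB=E^{(1)}-E^{(2)}$. Integrating in $t$ shows
that $B=0$ near each point of $\R\times(\partial M\setminus\Gamma)$.
\end{proof}

\section{Geometric optics}\label{sec:GO}

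\begin{defn}\label{def:sight}
A unit speed geodesic $\gamma:[0,\ell_0]\to M$ is a \emph{line of sight} to
$x_0=\gamma(\ell_0)$ if
\begin{itemize}
\item[i)] $\gamma(0)\in\Gamma$, and $\gamma$ meets $\partial M$ only at
$\gamma(0)$ and possibly at $x_0$, transversally in each case;
\item[ii)] $\gamma$ is the only shortest path in $M$ between its endpoints, and
no two of its points are conjugate.
\end{itemize}
For $x_0\in\Gamma$ we allow $\ell_0=0$, with any direction that points strictly
into $M$. We let $\ell(x)$ be the infimum of the lengths of the lines of sight
to $x$, with $\ell(x)=\infty$ if there is none. The set $\Gamma$
\emph{illuminates} $M$ if $\ell$ is finite everywhere.
\end{defn}

In a Euclidean domain, condition ii) holds automatically.

Fix $T\in(0,\infty]$, a point $p=(t_0,x_0)$, and a line of sight $\gamma$ to
$x_0$ with $t_0+\ell_0<T$. If $x_0\in\Gamma$ we always take $\ell_0=0$. There
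are two cases:
\[
\text{(I)}\quad x_0\text{ is an interior point, or }x_0\in\Gamma;
\qquad\qquad
\text{(II)}\quad x_0\in\partial M\setminus\Gamma .
\]

Enlarge $M$ slightly and prolong $\gamma$ backwards to a point
$y=\gamma(-\epsilon_0)$. For small $\epsilon_0$ the prolonged geodesic is
embedded and has no conjugate points. Hence the radial coordinate $\rho$ of
$\exp_y$ is a smooth function near $\gamma([0,\ell_0])$, with $|\nabla\rho|=1$,
and with $\nabla\rho=\dot\gamma$ along $\gamma$. If $z$ is close to $\gamma(0)$
and $x$ is close to $x_0$, then by ii) and compactness every shortest path from
$z$ to $x$ stays in the domain of $\rho$. Therefore
\begin{equation}\label{eq:achronal}
\rho(x)\le\rho(z)+d(z,x)\qquad\text{for such $z$ and $x$.}
\end{equation}

Every geodesic that arrives at $x_0$ in a direction close to that of $\gamma$
is again a line of sight. Indeed, condition i) and the absence of conjugate
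points persist. Such a geodesic is an integral curve of $\nabla\rho$ for a
nearby choice of $y$. A shortest path with the same endpoints stays in the
domain of this $\rho$, so its length is at least the increment of $\rho$, with
equality only for that integral curve.

We take as phase and ray field
\[
\psi=t-t_0+\rho(x)-\rho(x_0),\qquad L=\partial_t-\nabla\rho .
\]
Then $L\psi=0$, and the ray through $p$ reaches $\R\times\Gamma$ at
$(t_0+\ell_0,\gamma(0))$. In case (II) we have $\partial_\nu\rho(x_0)>0$. We
then let $\rho'$ be the solution of $|\nabla\rho'|=1$ near $x_0$ with
$\rho'=\rho$ and $\partial_\nu\rho'=-\partial_\nu\rho$ on $\partial M$, and we
define $\psi'$ and $L'$ with $\rho'$ in place of $\rho$. Primes will always
refer to this reflected phase. Near $p$,
\begin{equation}\label{eq:sigma}
\sigma:=\psi'-\psi\ \text{ is comparable to }d(x,\partial M),
\qquad \kappa:=L\psi'=L'\psi>0 ,
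\end{equation}
because $\partial_\nu\sigma=-2\partial_\nu\rho$ and
$\kappa=2(\partial_\nu\rho)^2$ on the boundary.

Let $H_k(s)=s_+^k/k!$ for $k\ge0$, and let $H_{k-1}=H_k'$ for all $k$, so that
$H_{-1}$ is the Dirac mass. For a parameter $\tau$ we have
\begin{equation}\label{eq:conj}
Q\big(aH_k(\tau-\psi)\big)=(Qa)H_k(\tau-\psi)-2(\cL a)H_{k-1}(\tau-\psi),
\end{equation}
where $\cL=L+\frac12(\Box\psi+Y\psi)$. This leads to the transport equations
\begin{equation}\label{eq:transport}
\cL a_m=0,\qquad 2\cL a_{k+1}=Qa_k\quad(m\le k<N),
\end{equation}
and to the same equations with $\cL'$ and $a_k'$.

\begin{lemma}\label{lem:GO}
Let $m\in\{-1,0\}$. There are a neighborhood $U$ of $p$, an integer $N$ and a
function $\chi\in C_0^\infty((-\infty,T)\times\Gamma)$ such that each operator
$Q$ as above has solutions in $U$ of the form
\begin{equation}\label{eq:GO}
v^\tau=\sum_{k=m}^N\Big(a_kH_k(\tau-\psi)-a_k'H_k(\tau-\psi')\Big)+r^\tau,
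\qquad|\tau|\le1,
\end{equation}
with the following properties. The primed terms are absent in case (I).
\begin{itemize}
\item[i)] The amplitudes are smooth, do not depend on $\tau$, and satisfy
\eqref{eq:transport}. The function $a_m$ has no zeros. In case (II),
$a_k'=a_k$ on the boundary.
\item[ii)] The map $\tau\mapsto r^\tau$ is continuous into $C^2(\overline U)$,
and $r^\tau$ vanishes on the boundary and in $\{\psi\ge\tau\}$.
\item[iii)] For $\theta\in C_0^\infty(-1,1)$ we have
$\int\theta(\tau)v^\tau d\tau=v^h$ in $U$, where
$h=\chi\int\theta(\tau)H_m(\tau-\psi)\,d\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $t_1$ slightly smaller than $t_0$. Let $\chi$ be supported in a very small
neighborhood of $(t_0+\ell_0,\gamma(0))$ and equal to $1$ at that point. Solve
\eqref{eq:transport} backwards along the rays that start in $\supp\chi$, with
boundary values $\chi$ for $a_m$ and $0$ for the other amplitudes, and extend
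the amplitudes by zero outside this tube of rays.

In case (I) the tube does not meet the boundary again in $\{t\ge t_1\}$. In
case (II) it meets the boundary once more, transversally and close to $p$.
There we set $a_k'=a_k$, and we solve the primed equations backwards until time
$t_1$. In both cases the sum in \eqref{eq:GO} is defined on
$[t_1,\infty)\times M$, and its boundary value is $\chi H_m(\tau-\psi)$. By
\eqref{eq:conj}, $Q$ maps it to
\[
(Qa_N)H_N(\tau-\psi)-(Qa_N')H_N(\tau-\psi'),
\]
which is of class $C^{N-1}$ and vanishes for $t\gg0$. Let $r^\tau$ cancel this
error, with zero boundary values and $r^\tau=0$ for $t\gg0$. For large $N$,
$r^\tau$ is of class $C^2$ and depends continuously on $\tau$. Property iii)
follows from uniqueness for the mixed problem, and i) holds if $U$ is small.

If $\theta$ is supported in $(-1,\tau)$, then $h$ is supported in
$\{\psi\le\tau\}$. By finite speed of propagation and \eqref{eq:achronal},
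$v^h=0$ in $U\cap\{\psi>\tau\}$. The explicit terms of \eqref{eq:GO} also
vanish there for parameter values below $\tau$, since $\psi'\ge\psi$. As
$\theta$ is arbitrary, the rest of ii) follows by continuity in $\tau$.
\end{proof}

If $G$ is smooth and has no zeros, then $Gv^\tau$ is a family of the form
\eqref{eq:GO} for the operator $GQG^{-1}$, and i) and ii) still hold. This is
because the transport operator of $GQG^{-1}$ is $G\cL G^{-1}$.

\section{Green's formula}\label{sec:Green}

A \emph{free wave} for $P$ is a smooth solution of $Pu=0$ in $\R\times M$ that
vanishes on $\R\times\partial M$. Let $u$ be a free wave, and suppose that $h$
is supported in $\{t>t_1\}$. Integration by parts gives
\begin{equation}\label{eq:Green}
\int_{\R\times\partial M}h\,\partial_\nu u
=-\int_{\{t_1\}\times M}\big(v^h\partial_tu-u\,\partial_tv^h+2iA_0uv^h\big).
\end{equation}
In the same way, with $\Lambda^th=(\partial_\nu-iA\cdot\nu)v^h$,
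\begin{equation}\label{eq:transpose}
\int_{\R\times\partial M}h\,\Lambda f=\int_{\R\times\partial M}f\,\Lambda^th .
\end{equation}

Each free wave $u_1$ for $P_1$ coincides for $t\le0$ with exactly one free wave
$u_2$ for $P_2$. We shall first solve the inverse problem with the data
\begin{equation}\tag{D}\label{D}
\partial_\nu u_1=\partial_\nu u_2\ \text{ on }(0,T)\times\Gamma
\ \text{ for all such pairs }u_1,u_2 .
\end{equation}

\begin{lemma}\label{lem:dual}
Condition \eqref{D} holds if and only if $v_1^h=v_2^h$ for $t\le0$, for every
$h\in C_0^\infty((-\infty,T)\times\Gamma)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:Green} to both operators, with $t_1<0$. The Cauchy data of
$u_1=u_2$ at time $t_1$ can be any smooth functions supported in the interior
of $M$. Hence \eqref{D} holds if and only if $v_1^h$ and $v_2^h$ always have
the same Cauchy data at time $t_1$. For $t\le0$ these two functions solve the
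same equation with the same boundary values, which completes the proof.
\end{proof}

\begin{lemma}\label{lem:support}
Assume \eqref{D}. Then
\begin{itemize}
\item[i)] $\varphi=0$ on $((-\infty,T)\times\Gamma)\setminus J^+(F)$;
\item[ii)] $e^{i\varphi}v_1^h=v_2^h$ outside $J^+(F)$, for every
$h\in C_0^\infty((-\infty,T)\times\Gamma)$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $e^{-i\varphi}u_1$ is a free wave for $\tilde P_1$, so it equals
$u_2$ outside $J^+(F)$. By \eqref{D},
$(e^{-i\varphi}-1)\partial_\nu u_1=0$ on the set in i).

Given a boundary point, there is a free wave with $\partial_\nu u_1=1$ at that
point. To see this, recall that the boundary is noncharacteristic. Borel's
lemma therefore gives a smooth function $\hat u$ with $\hat u=0$ and
$\partial_\nu\hat u=1$ on the boundary, such that $P_1\hat u$ vanishes there to
infinite order. The Cauchy data of $\hat u$ at the given time satisfy all the
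compatibility conditions, and they generate the required free wave.

Thus $e^{i\varphi}=1$ on the set in i). The complement of $J^+(F)$ is a past
set and $\varphi=0$ for $t\le0$, so i) follows by continuity in $t$.

Now let $w=e^{i\varphi}v_1^h-v_2^h$. It vanishes for $t\le0$ by Lemma
\ref{lem:dual}. The source $\tilde Q_1w=(Q_2-\tilde Q_1)v_2^h$ is supported in
$F$, and by i) the boundary value $(e^{i\varphi}-1)h$ is supported in $J^+(F)$.
This proves ii).
\end{proof}

\section{Energy flux through wave fronts}\label{sec:flux}

We keep the notation of Section \ref{sec:GO}, and $U$ is a small neighborhood
of $p$. For $\delta,s>0$ put
\[
D_\delta=\{t+d(x,x_0)<t_0+\delta\},\qquad
\eta=e^{-s(t-t_0)}\big(t_0+\delta-t-d(x,x_0)\big)_+ .
\]
A real vector field $J=J^0\partial_t+\mathbf J$ is \emph{future causal} if
$|\mathbf J|_g\le J^0$. Since $|\nabla d|\le1$, every such field satisfies
\begin{equation}\label{eq:eta}
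J\eta\le-s\,\eta\,J^0\qquad\text{almost everywhere.}
\end{equation}
We call a function on a subset of $U$ \emph{localized} if it vanishes in
$D_\delta\setminus K$ for some compact $K\subset U$.

The fronts $\{\psi=\tau\}$ are graphs over $M$, and we integrate over them with
the volume element $dx$ of $g$. Thus $\int d\tau\int_{\psi=\tau}$ is the
integral with respect to $dt\,dx$, and the flux of $J$ through a front is
$\int_{\psi=\tau}J\psi$. In this section the constants do not depend on
$\delta$, $\tau$, $s$ or $w$.

The first inequality is the usual energy estimate, in the form used in
\cite{KRS1,ORS}.

\begin{lemma}\label{lem:flux}
There are $C,s_0>0$ such that, for $s\ge s_0$,
\[
\int_{\psi=\tau}\eta\big(|Lw|^2+|w|^2\big)
\le\frac Cs\int_{\psi<\tau}\eta\,|Qw|^2
\]
for all localized $w\in C^2(U\cap\{\psi\le\tau\})$ that vanish on
$\R\times\partial M$. The same holds with $\psi'$ and $L'$.
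\end{lemma}

\begin{proof}
Let $J^0=|w_t|^2+|\nabla w|^2+|w|^2$ and
$J=J^0\partial_t-2\re(\bar w_t\nabla w)$. This field is future causal and
tangent to $\R\times\partial M$. Moreover
\[
J\psi\ge|Lw|^2+|w|^2,\qquad
\dv J=2\re\big(\bar w_t(\Box w+w)\big)\le CJ^0+2(J^0)^{1/2}|Qw| .
\]
Integrate $\dv(\eta J)$ over $\{\psi<\tau\}$ and use \eqref{eq:eta}.
\end{proof}

The second inequality concerns case (II) and the wedge between the two fronts,
\[
W_\tau=U\cap\{\psi\le\tau\le\psi'\}.
\]
The wedge touches the boundary only along its edge. Its upper face is
$\{\psi=\tau\}$ and its lower face is $\{\psi'=\tau\}$. Two features of the
inequality are essential: only derivatives along the rays occur on the faces,
and the constant in front of the flux through the lower face is $1$.

\begin{lemma}\label{lem:wedge}
If $U$ is small enough, there is $s_0>0$ such that, for $s\ge s_0$,
\[
\int_{\psi=\tau}\eta\,\sigma|\cL w|^2
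\le\int_{\psi'=\tau}\eta\,\sigma|\cL'w|^2
+\int_{W_\tau}\eta\,\sigma|Qw|^2
\]
for all localized $w\in C^2(W_\tau)$.
\end{lemma}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ denote the Lorentzian metric $dt^2-g$. The
fields $L$ and $L'$ are the gradients of $\psi$ and $\psi'$ in this metric.
They are null, and $\langle L,L'\rangle=\kappa$. Choose a smooth frame
$S_1,\dots,S_{n-1}$ of their orthogonal complement with
$\langle S_a,S_b\rangle=-\delta_{ab}$, and write $|Sw|^2=\sum_a|S_aw|^2$. Then
$S_a\psi=S_a\psi'=0$ and
\[
Q=\frac2\kappa L'L-\sum_aS_a^2+c_1L+c_2L'+\sum_ad_aS_a+q
\]
with smooth coefficients. Applying $Q-q$ to $\psi$ gives
$c_2\kappa=\Box\psi+Y\psi$. Hence the term $c_2L'$ is exactly what is needed to
replace $L$ by $\cL$:
\[
Qw=\frac2\kappa L'\cL w-\sum_aS_a^2w+O\big(|\cL w|+|Sw|+|w|\big).
\]
Also $[L,S_a]\psi=0$, so $[L,S_a]$ is a combination of $L$ and the $S_b$. It
follows that $S_a\cL w=LS_aw+O(|\cL w|+|Sw|+|w|)$. Multiplying $Qw$ by
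$\overline{\cL w}$, we obtain
\begin{equation}\label{eq:divJ}
\dv J=2\re\big(\overline{\cL w}\,Qw\big)+O\big(|\cL w|^2+|Sw|^2+|w|^2\big),
\end{equation}
where
\[
J=\frac2\kappa|\cL w|^2L'+|Sw|^2L
-2\sum_a\re\big(\overline{\cL w}\,S_aw\big)S_a .
\]
The Cauchy--Schwarz inequality gives $\langle J,J\rangle\ge0$. From
$1=\langle dt,dt\rangle=2/\kappa-\sum_a(S_at)^2$ we get
$\sum_a(S_at)^2<2/\kappa$, and therefore
$J^0\ge c\,(|\cL w|^2+|Sw|^2)$ with $c>0$. In particular $J$ is future causal.

Define $J'$ by exchanging the roles of the two phases. It has the corresponding
properties, and
\begin{equation}\label{eq:fluxes}
J\psi=2|\cL w|^2,\qquad J'\psi'=2|\cL'w|^2,\qquad
J\psi'=J'\psi=\kappa|Sw|^2 .
\end{equation}

On $W_\tau$ the functions $\alpha=\tau-\psi$ and $\beta=\psi'-\tau$ are
nonnegative, and $\alpha+\beta=\sigma$. Consider the future causal field
\[
X=\beta J+\alpha J'+\alpha|w|^2L' .
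\]
It satisfies $X^0\ge c\,\mathcal E$, where
$\mathcal E=\beta|\cL w|^2+\alpha|\cL'w|^2+\sigma|Sw|^2$. When we compute its
divergence, the derivatives that fall on $\beta$ and $\alpha$ in the first two
terms contribute $J\psi'-J'\psi$, which is zero by \eqref{eq:fluxes}. For the
last term,
\[
\dv(\alpha|w|^2L')\le-\kappa|w|^2+\alpha|\cL'w|^2+C\alpha|w|^2 .
\]
Together with \eqref{eq:divJ} and its analogue for $J'$, this gives
\[
\dv X\le C\mathcal E+(C\sigma-\kappa)|w|^2+\sigma|Qw|^2 .
\]
Take $U$ so small that $C\sigma\le\kappa$, and $s$ so large that $cs\ge C$. By
\eqref{eq:eta} we then have $\dv(\eta X)\le\eta\sigma|Qw|^2$.

Finally, \eqref{eq:fluxes} shows that $X\psi=2\sigma|\cL w|^2$ on the face
$\alpha=0$, and that $X\psi'=2\sigma|\cL'w|^2$ on the face $\beta=0$. The
divergence theorem on $W_\tau$ completes the proof.
\end{proof}

\section{The main theorem}\label{sec:main}

We begin with the problem in which free waves are observed on $\Gamma$. No
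stationarity is needed for it.

\begin{thm}\label{thm:main}
Let $0<T\le\infty$. Suppose that the two pairs of potentials coincide for
$t\le0$, and that \eqref{E} and \eqref{D} hold. Let $\cO\subset\R\times M$ be an
open past set such that $t+\ell(x)<T$ for all $(t,x)\in\cO$ with $t\ge0$. Then
the two pairs are gauge equivalent in $\cO$, with the gauge \eqref{eq:phi}.
\end{thm}

\begin{proof}
It suffices to show that $F\cap\cO=\emptyset$. For then $\cO$ does not meet
$J^+(F)$, and Lemma \ref{lem:support} gives $\varphi=0$ on
$\cO\cap(\R\times\Gamma)$.

Suppose that $p_1\in F\cap\cO$. Let $p=(t_0,x_0)$ be a point of the compact set
$F\cap J^-(p_1)$ at which $t$ is smallest. Then $p\in\cO$ and
$F\cap J^-(p)=\{p\}$. The compact sets
\[
K_\delta=\overline{D_\delta}\cap J^+(F)
\]
decrease to $J^-(p)\cap J^+(F)=\{p\}$ as $\delta\to0$. Hence $K_\delta$ lies in
any given neighborhood $U$ of $p$ once $\delta$ is small. A function that
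vanishes outside $J^+(F)$ is then localized in the sense of Section
\ref{sec:flux}.

Choose a line of sight to $x_0$ with $t_0+\ell_0<T$. Let $v_1^\tau$ and
$v_2^\tau$ be the solutions given by Lemma \ref{lem:GO} for $Q_1$ and $Q_2$,
and put $\tilde v_1^\tau=e^{i\varphi}v_1^\tau$. We take $U$ so small that the
phases have modulus less than $1$ in it. Lemma \ref{lem:GO}\,iii), Lemma
\ref{lem:support}\,ii) and continuity in $\tau$ give
\begin{equation}\label{eq:agree}
\tilde v_1^\tau=v_2^\tau\quad\text{in }U\setminus J^+(F),\qquad|\tau|<1 .
\end{equation}
We shall prove that $\tilde Q_1=Q_2$ near $p$, which contradicts $p\in F$.

\medskip
\emph{Case (I).} We first remove the difference of the zeroth order terms. If
$x_0\in\Gamma$, let $\zeta\in C_0^\infty((-\infty,T)\times\Gamma)$ equal $1$
near $p$; otherwise let $\zeta=0$. Let $G$ solve
\[
(\tilde Q_1-q_2)G=0,\qquad
G|_{\R\times\partial M}=1+\zeta(e^{i\varphi}-1),\qquad
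G=1\ \text{ for }t\le0 .
\]
The function $G-1$ has source $q_2-\tilde q_1$, which is supported in $F$, and
its boundary value is supported in $J^+(F)$ by Lemma \ref{lem:support}\,i).
Hence $G=1$ outside $J^+(F)$. In particular $G(t,x_0)=1$ for $t<t_0$, so
$G(p)=1$, and we may assume that $G$ has no zeros in $U$. There
\[
\hat Q:=G^{-1}\tilde Q_1G=Q_2+Z,\qquad
Z=\tilde Y_1-Y_2+2G^{-1}\big(G_t\,\partial_t-\nabla G\big),
\]
and the vector field $Z$ vanishes outside $J^+(F)$.

Take $m=0$ and $w=G^{-1}\tilde v_1^\tau-v_2^\tau$ in $U\cap\{\psi\le\tau\}$.
This function is of class $C^2$, vanishes on the boundary, and is localized by
\eqref{eq:agree}. It satisfies
\[
|\hat Qw|=|Zv_2^\tau|\le C|Z| .
\]
On $\{\psi=\tau\}$ it equals $\hat a-a$, where $\hat a$ and $a$ are the leading
amplitudes of the two waves. The transport operators of $\hat Q$ and $Q_2$ are
related by $\hat\cL=\cL_2+\frac12Z\psi$, so
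$\hat\cL(\hat a-a)=-\frac12(Z\psi)a$. Since $a$ has no zeros, after shrinking
$U$ we obtain
\[
|Z\psi|\le C(|Lw|+|w|)\quad\text{on }\{\psi=\tau\}.
\]
Apply Lemma \ref{lem:flux} and integrate over $|\tau|<1$. The result is
\begin{equation}\label{eq:Z}
\int_U\eta\,|Z\psi|^2\le\frac Cs\int_U\eta\,|Z|^2 .
\end{equation}

The directions at $x_0$ of the lines of sight with $t_0+\ell_0<T$ contain an
open subset of the unit sphere. Since $n\ge2$, we can choose $n+1$ of them that
are affinely independent. The differentials of the corresponding phases
$\psi_0,\dots,\psi_n$ form a basis of covectors near $p$, so that
$|Z|^2\le C\sum_i|Z\psi_i|^2$ in a small $U$. Adding the $n+1$ inequalities
\eqref{eq:Z} and taking $s$ large, we find that $Z=0$ in $U\cap D_\delta$.

The $\partial_t$ component of $Z$ is $2G^{-1}G_t$. Hence $G_t=0$ in
$U\cap D_\delta$, and also in the rest of $D_\delta$, where $G=1$. As $D_\delta$
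is a past set, $G=1$ throughout $D_\delta$. Thus $\tilde Q_1=\hat Q=Q_2$ near
$p$.

\medskip
\emph{Case (II).} By Proposition \ref{prop:E} we may assume that
$Q_2=\tilde Q_1+\cV$ in $U$, where $\cV=V^{(2)}-V^{(1)}$. The two operators
therefore have the same transport operators $\cL$ and $\cL'$. Fix $U$ and $s$
so that Lemmas \ref{lem:flux} and \ref{lem:wedge} hold for $\tilde Q_1$. The
constants below do not depend on $\delta$ or $\tau$. Put
\[
I=\int_U\eta\,\sigma^2|\cV|^2 .
\]
We shall show that $I=0$ for small $\delta$.

Take $m=-1$ and $w=\tilde v_1^\tau-v_2^\tau$, so that
$\tilde Q_1w=\cV v_2^\tau$. Let $a$ and $a'$ be the leading amplitudes of
$v_2^\tau$, and let $b_k$ and $b_k'$ be the amplitudes of $w$.

We claim that $b_{-1}=b_{-1}'=0$ in $U\cap D_\delta$. By \eqref{eq:agree} both
vanish there outside $K_\delta$, since the two fronts are distinct away from
the boundary. They satisfy $\cL b_{-1}=0$ and $\cL'b_{-1}'=0$. A ray of $L'$
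followed backwards from a point of $K_\delta\cap D_\delta$ stays in $D_\delta$,
moves away from the boundary, and leaves $K_\delta$ while still in $U$. Hence
$b_{-1}'=0$. A ray of $L$ followed backwards either leaves $K_\delta$ in the
same way or hits the boundary, where $b_{-1}=b_{-1}'$. This proves the claim.

Subtracting the next transport equations now gives
\[
2\cL b_0=-\cV a,\qquad 2\cL'b_0'=-\cV a'\qquad\text{in }U\cap D_\delta .
\]
Let $w^+$ and $w^-$ be the restrictions of $w$ to the interiors of $W_\tau$ and
of $U\cap\{\psi'\le\tau\}$. They extend as localized $C^2$ functions to these
closed regions. By \eqref{eq:GO} we have $w^+=b_0$ on $\{\psi=\tau\}$, and
$w^+=w^-+b_0'$ on $\{\psi'=\tau\}$. Therefore, in $D_\delta$,
\begin{equation}\label{eq:faces}
\begin{aligned}
\cL w^+&=-\tfrac12\cV a&&\text{on }\{\psi=\tau\},\\
\cL'w^+&=\cL'w^--\tfrac12\cV a'&&\text{on }\{\psi'=\tau\}.
\end{aligned}
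\end{equation}

In $\{\psi'<\tau\}$ the function $v_2^\tau$ is the restriction of a function on
$U$ that is bounded in $C^2$, uniformly in $\tau$, and vanishes on the
boundary. By \eqref{eq:sigma} we get $|\tilde Q_1w^-|\le C\sigma|\cV|$. The
function $w^-$ also vanishes on the boundary, so Lemma \ref{lem:flux} yields
\begin{equation}\label{eq:inner}
\int_{\psi'=\tau}\eta\,|\cL'w^-|^2\le CI .
\end{equation}
Since $a'=a$ on the boundary, $|a'|^2\le|a|^2+C\sigma$. Hence \eqref{eq:faces}
implies that on the lower face of the wedge
\[
\sigma|\cL'w^+|^2\le\tfrac14\sigma|a\cV|^2+C\sigma^2|\cV|^2+C|\cL'w^-|^2 .
\]
Inside the wedge we have $|\tilde Q_1w^+|\le C|\cV|$. We insert these bounds,
together with \eqref{eq:faces} and \eqref{eq:inner}, in Lemma \ref{lem:wedge}.
With $\mu=\eta\,\sigma|a\cV|^2$ we arrive at
\begin{equation}\label{eq:key}
\int_{\psi=\tau}\mu-\int_{\psi'=\tau}\mu
\le C\int_{\psi'=\tau}\eta\,\sigma^2|\cV|^2
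+C\int_{W_\tau}\eta\,\sigma|\cV|^2+CI .
\end{equation}

The function $\eta\cV$ is supported in $K_\delta$. Let $\epsilon$ be the
maximum of $|\psi|$ and $|\psi'|$ on $K_\delta$; it tends to $0$ with $\delta$.
Multiply \eqref{eq:key} by $\epsilon-\tau$ and integrate over
$|\tau|\le\epsilon$. The left side becomes
\[
\int_U\mu\,\big((\epsilon-\psi)-(\epsilon-\psi')\big)
=\int_U\eta\,\sigma^2|a\cV|^2\ge cI .
\]
On the right side we have $0\le\epsilon-\tau\le2\epsilon$, and each point
belongs to $W_\tau$ for an interval of values of $\tau$ of length $\sigma$. So
the right side is at most $C\epsilon I$. For small $\delta$ this forces $I=0$.
Hence $\cV=0$ near $p$, and the proof is complete.
\end{proof}

To pass to the Dirichlet to Neumann operator we use Tataru's theorem
\cite{Tat}, in the following global form; see \cite{LL}.

\begin{quote}\itshape
Suppose that the coefficients of $Q$ do not depend on $t$, and that
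$T_0>2\max_{x\in M}d(x,\Gamma)$. Let $v$ be a smooth solution of $Qv=0$ in
$(-T_0,0)\times M$ with $v=0$ on $(-T_0,0)\times\partial M$ and
$\partial_\nu v=0$ on $(-T_0,0)\times\Gamma$. Then $v=0$.
\end{quote}

In the next theorem the potentials are no longer assumed to coincide for all
$t\le0$.

\begin{thm}\label{thm:DN}
Let $\Gamma$ illuminate $M$, and let $T_0>2\max_{x\in M}d(x,\Gamma)$. Suppose
that the two pairs of potentials coincide and do not depend on $t$ for
$-T_0\le t\le0$, and that \eqref{E} holds. If
\[
\Lambda_1f=\Lambda_2f\ \text{ on }\R\times\Gamma
\qquad\text{for all }f\in C_0^\infty(\R\times\Gamma),
\]
then the two pairs are gauge equivalent in $\R\times M$.
\end{thm}

\begin{proof}
Let $h\in C_0^\infty(\R\times\Gamma)$. By \eqref{eq:transpose},
$\Lambda_1^th=\Lambda_2^th$ on $\R\times\Gamma$. For $-T_0<t<0$ the function
$v=v_1^h-v_2^h$ solves the common stationary equation, vanishes on the
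boundary, and has $\partial_\nu v=0$ on $\Gamma$. By Tataru's theorem, $v=0$
for these $t$.

Now replace both pairs of potentials in $\{t\le-T_0\}$ by their common
stationary values. This does not change $v_j^h$ for $t>-T_0$. For the modified
operators we therefore have $v_1^h=v_2^h$ for all $t\le0$. By Lemma
\ref{lem:dual} they satisfy \eqref{D} with $T=\infty$. Theorem \ref{thm:main},
with $\cO=\R\times M$, shows that the original pairs are gauge equivalent in
$\{t>-T_0\}$, with the gauge \eqref{eq:phi}.

The reflection $R(t,x)=(-T_0-t,x)$ transforms $Q_j$ into the operator
\eqref{eq:P} with potentials $(-R^*\cA^{(j)},R^*V^{(j)})$, and transforms
$\Lambda_j^t$ into its Dirichlet to Neumann operator. These operators satisfy
the hypotheses of the theorem. The first part of the proof then gives gauge
equivalence in $\{t<0\}$. Both gauges vanish for $-T_0<t<0$, so they fit
together.
\end{proof}

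The first part of the proof uses only sources that act during the stationary
interval, and these may be placed on any other nonempty open set
$\Gamma'\subset\partial M$ with $T_0>2\max_xd(x,\Gamma')$. Thus, for $t>0$, the
potentials are also determined when sources and receivers lie on disjoint sets.

\begin{cor}\label{cor:convex}
Let $\partial M$ be strictly convex, and let $\Gamma\subset\partial M$ be any
nonempty open set. Then $\Gamma$ illuminates $M$, so Theorem \ref{thm:DN}
applies. In Theorem \ref{thm:main} one may take
\[
\cO=\{(t,x):t+d(x,\Gamma)<T\}.
\]
\end{cor}

\begin{proof}
We show in Appendix A that $\ell(x)=d(x,\Gamma)$ for all $x\in M$.
\end{proof}

This set $\cO$ is optimal. By finite speed of propagation, the data in
\eqref{D} do not depend on the values of the potentials outside
$\overline{\cO}$.

\section{Presence of obstacles}\label{sec:obst}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded smooth domain. Let
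$\Omega_1,\dots,\Omega_r$ be smooth domains whose closures are disjoint and
contained in $\Omega$, and assume that
$M=\overline\Omega\setminus\bigcup_k\Omega_k$ is connected. We take
$\Gamma=\partial\Omega$, so that the solutions vanish on the obstacles and no
measurement is made there. We impose the geometric condition
\begin{itemize}
\item[(G)] from each $x\in M\setminus\partial\Omega$ there starts a half-line
that meets $\bigcup_k\overline{\Omega_k}$ at most at $x$, and that is
transversal to $\partial\Omega_k$ if $x\in\partial\Omega_k$.
\end{itemize}
The obstacles need not be convex, and rays may be trapped between them.

\begin{thm}\label{thm:obst}
Assume (G). Suppose that the two pairs of potentials coincide and do not depend
on $t$ during a time interval longer than $2\max_xd(x,\partial\Omega)$, and
that their electric fields coincide near the obstacles. If their Dirichlet to
Neumann operators agree on $\R\times\partial\Omega$, then they are gauge
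equivalent in $\R\times M$.

Condition (G) holds if the obstacles are convex and either $r\le n$, or their
closures have pairwise disjoint orthogonal projections onto some hyperplane.
\end{thm}

\begin{proof}
The directions of the half-lines from $x$ that are allowed in (G) form an open
set. Apply Sard's theorem to the radial projection of $\partial\Omega$ from
$x$. It shows that one of these half-lines meets $\partial\Omega$ only
transversally. Its initial segment, traversed backwards, is a line of sight to
$x$. Thus $\Gamma$ illuminates $M$, and Theorem \ref{thm:DN} applies after a
translation in time.

Now let the obstacles be convex and let $x\in M$. In both of the stated cases
there is a line $x+\R\omega$ that meets the closure of at most one obstacle.
In the second case, take $\omega$ normal to the hyperplane. In the first case,
number the obstacles so that $x\notin\overline{\Omega_k}$ for $k\ge2$. Choose
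vectors $e_k$ with $e_k\cdot(y-x)>0$ for $y\in\overline{\Omega_k}$, and take
$\omega$ orthogonal to $e_2,\dots,e_r$.

Call the exceptional obstacle $\Omega_1$. Nearby lines through $x$ still miss
the closures of the others. Choose $e_1\ne0$ with $e_1\cdot(y-x)\ge0$ on
$\overline{\Omega_1}$; if $x\in\partial\Omega_1$, this is a normal vector.
After perturbing $\omega$ and possibly changing its sign, we have
$e_1\cdot\omega<0$. The half-line from $x$ in the direction $\omega$ then
satisfies (G).
\end{proof}

The corresponding theorem of \cite{Sal} requires a plane through each point
that avoids the obstacles. It is stated for $n\ge3$, with a single obstacle when
$n=3$. Here a half-line suffices. On the other hand, that theorem needs neither
a stationary interval nor condition \eqref{E}, so neither result contains the
other.

\section*{Appendix A: Auxiliary results}
\subsubsection*{Lines of sight when the boundary is strictly convex}

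\textit{\textbf{Lemma.} If $\partial M$ is strictly convex, then
$\ell(x)=d(x,\Gamma)$ for every nonempty open $\Gamma\subset\partial M$ and
every $x\in M$.}

\begin{proof}
Clearly $\ell(x)\ge d(x,\Gamma)$, and both vanish on $\Gamma$. By strict
convexity we can attach to $M$ an end $\partial M\times[0,\infty)$ with metric
$dr^2+g_r$, where $\partial_rg_r$ is positive definite. This gives a smooth
complete manifold $\tilde M$. Along a unit speed geodesic in the end, $r$ is
convex, and $\ddot r\ge c(1-\dot r^2)$ for some $c>0$ as long as $r\le1$. In
particular, a geodesic that leaves $M$ never returns. A geodesic tangent to
$\partial M$ lies outside $M$ on both sides of the point of tangency.

Let $x\in M\setminus\Gamma$ and $z_*\in\Gamma$, and put $y=(z_*,r_0)$ with
$r_0>0$ small. Take a shortest geodesic in $\tilde M$ from $x$ to $y$, and let
$z$ be its last point in $M$. At arclength $s$ beyond $z$ we have
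$\dot r\ge\tanh(cs)$. Hence the length of the part from $z$ to $y$ tends to $0$
with $r_0$. For small $r_0$ it follows that $z\in\Gamma$, and so $z\ne x$.

By the remarks above, the part from $x$ to $z$ lies in $M$ and meets
$\partial M$ only at its endpoints, transversally. It can be prolonged as a
shortest geodesic, so it is the unique shortest path between its endpoints and
has no conjugate points. Traversed backwards, it is a line of sight to $x$ of
length at most $d(x,z_*)+r_0$. Since $z_*$ and $r_0$ are arbitrary,
$\ell(x)\le d(x,\Gamma)$.
\end{proof}

\end{document}
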